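\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\diag}{diag}
\newcommand{\eps}{\varepsilon}
\newcommand{\QQ}{\mathbb{Q}}\newcommand{\RR}{\mathbb{R}}\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}\newcommand{\NN}{\mathcal{N}}
\newcommand{\DD}{\mathcal{D}}\newcommand{\PP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fb}{\mathfrak{b}}\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}\newcommand{\fe}{\mathfrak{e}}\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\fl}{\mathfrak{l}}\newcommand{\fm}{\mathfrak{m}}
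\newcommand{\fn}{\mathfrak{n}}\newcommand{\fp}{\mathfrak{p}}\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bn}{\mathbf{n}}\newcommand{\ba}{\mathbf{a}}\newcommand{\bd}{\mathbf{d}}

\begin{document}

\title{The Titchmarsh divisor problem over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Titchmarsh divisor problem, number fields, shifted convolution sums, Hecke eigenvalues, Poincar\'e series}
\subjclass[2020]{Primary 11N37, 11F30; Secondary 11N13, 11R44}

\begin{abstract}
Let $F$ be a number field and let $h$ be a nonzero integer of $F$. We evaluate the sum of $\Lambda(\alpha)\tau(\alpha-h)$ over the integers $\alpha$ in a smoothly weighted region of volume $X$, saving any power of $\log X$, uniformly in $h$. A zero-free half-plane for Hecke $L$-functions improves the error term to $O(X^{47/48+\eps})$. When the divisor function $\tau$ is replaced by the Hecke eigenvalues of a cusp form on $\GL_2$ over $F$, the sum is $O(X^{31/32+\eps})$ unconditionally. For $F=\QQ$ and fixed $h$, both exponents hold with a sharp cut-off.
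\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a number field of degree $d$, with ring of integers $\OO$ and different $\fd$. We give $F_\infty=F\otimes\RR$ the Haar measure for which $\OO$ has covolume $1$, and we write $\NN$ for the absolute norm of ideals and of elements of $F_\infty$. The von Mangoldt, M\"obius, divisor and Euler functions $\Lambda,\mu,\tau,\varphi$ are defined on ideals, and on nonzero integers through the ideals they generate. We put
\[\zeta_F(1+s)=\kappa\bigl(s^{-1}+\gamma_F+O(s)\bigr),\]
and for $0\neq h\in\OO$ we put
\[E_h(s):=\prod_{\fp\mid h}\bigl(1-\NN\fp^{-1-s}\bigr)\prod_{\fp\nmid h}\left(1+\frac{\NN\fp^{-1-s}}{\NN\fp-1}\right).\]

Fix $W_1,W_2\in C_c^\infty(F_\infty^\times)$. Let $T\geq 2$ and $X:=T^d$. For arithmetic functions $f_1,f_2$ consider
\[\cS(f_1,f_2):=\sum_{\alpha\in\OO}f_1(\alpha)f_2(\alpha-h)\,W_1\left(\frac{\alpha}{T}\right)W_2\left(\frac{\alpha-h}{T}\right).\]
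The Titchmarsh divisor problem for $F$ is to evaluate $\cS(\Lambda,\tau)$. We obtain its complete main term for every $F$, and we solve the cuspidal version of the problem with a power saving that does not depend on the field.

\begin{theorem}\label{theorem1}
For any $A>0$ we have, uniformly in $0\neq h\in\OO$,
\begin{multline}\label{titchmarsh}
\cS(\Lambda,\tau)=X\int_{F_\infty}W_1\left(x+\frac hT\right)W_2(x)
\Bigl\{E_h(0)\bigl(\log(X\NN x)+2\gamma_F\bigr)+2E_h'(0)\Bigr\}\,dx\\
+O\bigl(X(\log X)^{-A}\bigr).
\end{multline}
The error term can be replaced by $O(X^{47/48+\eps})$ provided that
\begin{equation}\label{zerofree}
L(s,\xi)\neq 0\qquad\text{for $\Re s>23/24$ and all unitary Hecke characters $\xi$ of $F$.}
\end{equation}
\end{theorem}

\begin{remark}
Opening $\tau$ leads to prime elements in residue classes to moduli of norm up to $X^{1/2}$. The Bombieri--Vinogradov theorem does not reach the largest of these moduli, and neither does a direct use of the Riemann hypothesis. Their contribution has the same order as the secondary term in \eqref{titchmarsh}.
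\end{remark}

\begin{theorem}\label{theorem2}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_2$ over $F$, and write $L(s,\pi)=\sum_\fn\lambda_\pi(\fn)\NN\fn^{-s}$. For $f\in\{\Lambda,\mu\}$ we have, uniformly in $0\neq h\in\OO$,
\[\cS(f,\lambda_\pi)\ll X^{31/32+\eps}.\]
\end{theorem}

There is no restriction on the signature or class number of $F$, nor on the conductor, central character or archimedean type of $\pi$. Over the rationals the weights can be removed without loss.

\begin{theorem}\label{theorem3}
Let $F=\QQ$ and fix an integer $h\neq 0$. With $\pi$ and $f$ as in Theorem~\ref{theorem2},
\[\sum_{|h|<n\leq x}f(n)\lambda_\pi(n-h)\ll x^{31/32+\eps}.\]
If no Dirichlet $L$-function vanishes in $\Re s>23/24$, then
\[\sum_{|h|<n\leq x}\Lambda(n)\tau(n-h)=E_h(0)\,x(\log x+2\gamma_\QQ-1)+2E_h'(0)\,x+O(x^{47/48+\eps}).\]
\end{theorem}

\begin{remark}
The main theorem of the recent preprint \cite{OA} states that Dirichlet $L$-functions have no zeros in $\Re s>7/8$. This supplies the hypothesis of Theorem~\ref{theorem3}. None of our proofs depends on that preprint.
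\end{remark}

For $F=\QQ$, Titchmarsh \cite{Ti} found the leading term under the generalized Riemann hypothesis, and Linnik \cite{Li} removed the hypothesis. The secondary term is due to Fouvry \cite{Fo} and to Bombieri, Friedlander and Iwaniec \cite{BFI}, who relied on the bounds of Deshouillers and Iwaniec \cite{DI} for sums of Kloosterman sums. Drappeau \cite{Dr} obtained a power saving under the generalized Riemann hypothesis, which Tang \cite{Ta} made explicit. Pitt \cite{Pi} proved an unconditional power saving for holomorphic cusp forms of level one. Assing, Blomer and Li \cite{ABL} made these results uniform in $h$ and treated all newforms. Higher divisor functions were recently handled by Hu, L\"u, Wang and Wu \cite{HLWW}. We know of no earlier exponents as small as those of Theorem~\ref{theorem3}.

For $F\neq\QQ$ the large sieve and theorems of Bombieri--Vinogradov type go back to Huxley \cite{Hu} and Hinz \cite{Hi}, and shifted convolution sums were decomposed spectrally by Blomer and Harcos \cite{BH2} and by Maga \cite{Ma}. As far as we know, neither \eqref{titchmarsh} nor a power saving as in Theorem~\ref{theorem2} was available for any such field.

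We split $\Lambda$ and $\mu$ by Heath-Brown's identity \cite{HB}. The bilinear sums lead to shifted convolution sums, for which we prove a bound of the same shape as those in \cite{Pi,ABL}. The other sums are treated as binary problems with a large level, as in the work of Topacogullari \cite{To}. Like Blomer and Harcos \cite{BH1}, we prescribe weights through the Kirillov model, view a shifted convolution sum as a Fourier coefficient of a product of two functions on the group, and measure that product by Sobolev norms; see also Venkatesh \cite{Ve}. We estimate the coefficient by the $L^2$-norm of a single Poincar\'e series, which requires only Weil's bound. Thus we need neither the Kuznetsov formula nor any approximation to the Ramanujan conjecture. Grimmelt and Merikoski \cite{GM} make a related use of automorphic kernels over $\QQ$.

The resulting estimate \eqref{mainbound} applies to the Fourier coefficients of any bounded smooth function on a congruence quotient. The divisor function is brought within its scope by the following observation: when the divisors are counted with a weight of logarithmic mean zero, the associated theta series is bounded. As a result, no main terms have to be computed for large moduli.

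\section{Bounds for horospherical integrals}

\subsection{Lattice points and congruence subgroups}

Implied constants may depend on $F$, $\pi$, $W_{1,2}$, $A$ and $\eps$. We put $\psi(x):=e^{2\pi i\Tr x}$. For an element or a vector over $F_\infty$, let $\|\cdot\|$ be the largest ordinary absolute value of its components. We write $x\sim B$ if $|x_v|\asymp B$ at every infinite place $v$. We may assume that $T$ is large and $\|h\|\ll T$.

A nonzero element $n$ of a fractional ideal $\fa$ satisfies $\|n\|\geq\NN\fa^{1/d}$. By packing, there are $O(B^d/\NN\fa)$ such elements with $\|n\|\leq B$. Summing over the divisors of an integral ideal $\fm$ gives
\begin{equation}\label{gcd}
\sum_{0\neq n\in\fa,\ \|n\|\leq B}\NN(n\fa^{-1},\fm)\ll\tau(\fm)B^d/\NN\fa,
\end{equation}
where $(\cdot,\cdot)$ denotes the greatest common divisor. By the unit theorem, every $x\in F_\infty^\times$ has a unit multiple that is $\sim\NN x^{1/d}$. Moreover, a principal ideal has $O(1)$ generators $n\sim B$, and an integral one has $O(\log^d(2+B))$ generators with $\|n\|\leq B$.

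Let $G:=\SL_2(F_\infty)$, a group of dimension $3d$. For $x\in F_\infty$, $Y>0$ and $\ell\in F^\times$ we put
\[\bn(x):=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
\ba(Y):=\begin{pmatrix}Y^{-1/2}&0\\0&Y^{1/2}\end{pmatrix},\quad
\bd(\ell):=\begin{pmatrix}\ell&0\\0&1\end{pmatrix}.\]
The letter $\DD$ denotes a monomial of order at most $2d$ in a fixed basis of the Lie algebra, acting as a left-invariant differential operator. Let $\cB_r$ be the ball of radius $r$ about the identity for a left-invariant Riemannian metric, scaled so that $\cB_2$ lies in an exponential chart. For a function on a congruence quotient of $G$, the norm $\|\cdot\|_2$ refers to the invariant probability measure. It is unchanged by right translation, by left translation by $\SL_2(F)$, and by conjugation by $\GL_2(F)$.

For a function $\phi$ on $G$ and $\ell\sim B$ we define the dilate
\[\phi^{[\ell]}(g):=\phi\bigl(\bd(\ell)\,g\,\bd(\ell)^{-1}\ba(1/B)\bigr),\]
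so that
\begin{equation}\label{dilate}
\phi^{[\ell]}(\bn(x)\ba(Y))=\phi(\bn(\ell x)\ba(Y/B)).
\end{equation}
The matrix $\bd(\ell)^{-1}\ba(1/B)$ is a scalar multiple of $\diag(B/\ell,1)$. Hence $\DD(\phi^{[\ell]})$ is a combination, with bounded coefficients, of the functions $(\DD'\phi)^{[\ell]}$ with $\ord\DD'\leq\ord\DD$.

Our basic functions will be invariant under a fixed principal congruence subgroup $\Gamma(q_0)$ of $\SL_2(\OO)$, where $q_0$ is a positive integer. Let $q$ be a fixed, sufficiently divisible multiple of $q_0$. For integral ideals $\fg\mid\fl$ we put
\[\Gamma(\fg,\fl):=\left\{\begin{pmatrix}a&b\\c&a'\end{pmatrix}\in\SL_2(\OO):\ a\equiv a'\equiv1\ (q\fg),\ b\in q\OO,\ c\in q\fl\right\}.\]
This group has index $O((\NN\fg\,\NN\fl)^{1+\eps})$ in $\SL_2(\OO)$.

\subsection{Poincar\'e series}

Let $\Gamma=\Gamma(\fg,\fl)$, let $\Phi$ be smooth on $\Gamma\backslash G$, and for $0\neq k\in\OO$ put
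\[\Phi_k(g):=q^{-d}\int_{F_\infty/q\OO}\Phi(\bn(x)g)\,\psi(-kx)\,dx.\]
Let $Y\gg1$ and $P\geq1$, and let $\cU$ be the image of $\bn(F_\infty)\ba(Y)\cB_1$ in $\Gamma\backslash G$. Suppose that for all $\DD$
\begin{equation}\label{sobolev}
\vol(\Gamma\backslash G)^{-1}\int_{\cU}|\DD\Phi|^2\leq K^2P^{2\ord\DD}.
\end{equation}
We shall prove that
\begin{equation}\label{key}
\Phi_k(\ba(Y))\ll K\,(Y\NN\fl\,\NN k)^\eps\,\NN\fg^{1/2}
\left\{\frac{P^d\,\NN\fl^{1/2}}{Y^{d/2}}+\frac{P^{d/4}\,\NN(k,\fl)^{1/4}}{Y^{d/4}}\right\}.
\end{equation}

As $2d>\frac12\dim G$, the Sobolev inequality on a ball of radius $1/P$ gives
\[|\Phi_k(\ba(Y))|^2\ll\sum_\DD P^{3d-2\ord\DD}\int_{\cB_{1/P}}|(\DD\Phi)_k(\ba(Y)g)|^2\,dg.\]
We estimate the integrals by duality. Let $\beta$ be a bounded function supported in $\cB_{1/P}$ with $\int_G|\beta|^2=1$. The Poincar\'e series
\[\PP(g):=\int_{F_\infty/q\OO}\sum_{\gamma\in\Gamma}\beta\bigl(\ba(Y)^{-1}\bn(-x)\gamma g\bigr)\psi(-kx)\,dx\]
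is supported in $\cU$, and unfolding shows that
\[\int_{\Gamma\backslash G}(\DD\Phi)\,\PP=q^d\int_G(\DD\Phi)_k(\ba(Y)g)\,\beta(g)\,dg.\]
By Cauchy--Schwarz and \eqref{sobolev},
\begin{equation}\label{duality}
|\Phi_k(\ba(Y))|^2\ll K^2P^{3d}(\NN\fg\,\NN\fl)^{1+\eps}\sup_\beta\int_{\Gamma\backslash G}|\PP|^2.
\end{equation}
The function $\beta^*(g):=\int_G\beta(gg')\overline{\beta(g')}\,dg'$ is bounded by $1$ and supported in $\cB_{2/P}$. Unfolding again,
\[\int_{\Gamma\backslash G}|\PP|^2=\iint_{(F_\infty/q\OO)^2}\sum_{\gamma\in\Gamma}\beta^*\bigl(\ba(Y)^{-1}\bn(-x)\gamma\bn(x')\ba(Y)\bigr)\psi(k(x'-x))\,dx\,dx'.\]

If an upper triangular $\gamma$ contributes, then its diagonal entries are bounded units, so they take $O(1)$ values. The sum over its upper right entry extends the $x$-integral to $F_\infty$, where $x$ is confined to a set of diameter $O(1/(PY))$. These $\gamma$ therefore contribute $O((PY)^{-d})$.

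The matrices with a given lower left entry $c\neq0$ form double cosets of $\bn(q\OO)$. These are indexed by the invertible residues $a$ modulo $qc$ with $a\equiv1\ (q\fg)$, the entry $a'$ being the inverse $\bar a$ modulo $qc$. Unfolding both integrals and shifting $x$, $x'$ by $a/c$, $-a'/c$, we see that they contribute $\mathrm{Kl}(c)I(c)$, where
\begin{align*}
\mathrm{Kl}(c)&:=\sum_{a}\psi\bigl(-k(a+\bar a)/c\bigr),\\
I(c)&:=\iint_{F_\infty^2}\beta^*\begin{pmatrix}-cx&-Y(1+c^2xx')/c\\c/Y&cx'\end{pmatrix}\psi(k(x'-x))\,dx\,dx'.
\end{align*}
Put $u=cx$ and $u'=cx'$. On the support of the integrand we have, at every place,
\[|c_v|\ll Y/P,\qquad|u_v+1|\ll1/P,\qquad|u'_v|\ll1,\qquad|1+u_vu'_v|\ll|c_v|/(PY).\]
Given $u_v$, these conditions confine $u'_v$ to a set of diameter $O(|c_v|/(PY))$. Indeed, if $|c_v|/(PY)$ is below a small constant then $|u_v|\gg1$, and otherwise $|u'_v|\ll1$ is enough. Hence
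\[I(c)\ll P^{-2d}\,Y^{-d}\,\NN c^{-1}.\]

For additive characters $\psi_1,\psi_2$ of $\OO/\fm$, the second having conductor $\ff$, we have the Weil bound
\[\sum_{a\in(\OO/\fm)^\times}\psi_1(a)\psi_2(\bar a)\ll\NN\fm^{1+\eps}\,\NN\ff^{-1/2}.\]
As over $\QQ$, this reduces to a prime power modulus for which one of the two characters is primitive, and then it follows from \cite{We} for primes and from Sali\'e's elementary argument for higher powers. We detect $a\equiv1\ (q\fg)$ by an average of additive characters in $a$, and obtain $\mathrm{Kl}(c)\ll\NN c^{1/2+\eps}\NN(k,c)^{1/2}$. Writing $(c)=\fl\fc$, we find
\[\sum_{\substack{0\neq c\in q\fl\\ \|c\|\ll Y/P}}\frac{|\mathrm{Kl}(c)|}{\NN c}
\ll Y^\eps\frac{\NN(k,\fl)^{1/2}}{\NN\fl^{1/2}}\sum_{\NN\fc\ll(Y/P)^d/\NN\fl}\frac{\NN(k,\fc)^{1/2}}{\NN\fc^{1/2}}.\]
The last sum is $O(\tau(k)(Y/P)^{d/2}\NN\fl^{-1/2})$. Altogether,
\[\int_{\Gamma\backslash G}|\PP|^2\ll\frac1{(PY)^d}+(Y\NN k)^\eps\frac{\NN(k,\fl)^{1/2}}{P^{5d/2}\,Y^{d/2}\,\NN\fl},\]
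and \eqref{key} follows from \eqref{duality}.

\subsection{Theta series}\label{thetasection}

Let $\fr,\fs$ be fractional ideals from a fixed finite set. Let $V$ be smooth and supported in a fixed compact subset of $(F_\infty^\times)^2$, with bounded derivatives up to a large fixed order. For $0<R\leq S$ put $z:=(S/R)^{1/2}$ and $L:=\fr\times(\fs\fd)^{-1}$, and define
\[\Xi(x,y):=\frac1{\NN\fs}\int_{F_\infty}V(x,t)\psi(ty)\,dt,\qquad
\Theta(g):=z^d\sum_{0\neq\xi\in L}\Xi(z\xi g).\]
The function $\Theta$ is left invariant under $\Gamma(q_0)$ for a suitable $q_0$. Poisson summation in $s$ gives
\begin{equation}\label{theta}
\sum_{r\in\fr,\ s\in\fs}V\left(\frac rR,\frac sS\right)\psi(rsx)=(RS)^{d/2}\,\Theta(\bn(x)\ba(RS)).
\end{equation}

Let $\sigma=\sigma(g)\ll1$ be the length of a shortest nonzero vector of $Lg$, and put $H(g):=\sigma^{-d}$. Since $Lg$ is an $\OO$-module, its first $d$ successive minima are comparable, and so are its last $d$. By Minkowski's second theorem the latter are $\asymp1/\sigma$. Therefore
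\begin{equation}\label{count}
\#\{0\neq\xi\in L:\|\xi g\|\leq y\}\ll(y/\sigma)^d(1+y\sigma)^d,\qquad y>0.
\end{equation}
Applying $\DD$ to $\Theta$ replaces $\Xi$ by its image $\DD\Xi$ under a differential operator with polynomial coefficients, and $\DD\Xi(\xi)\ll(1+\|\xi\|)^{-3d}$. Using \eqref{count} with $y=2^j/z$ for $j\geq0$, we get, uniformly in $z\geq1$,
\begin{equation}\label{thetaH}
\DD\Theta(g)\ll H(g).
\end{equation}
In a Siegel set with height coordinate $y$ we have $H\asymp y^{d/2}$, and the Haar measure has density $y^{-d}\,dy/y$. Hence the set where $H\geq t$ has measure $O(t^{-2})$, and
\begin{equation}\label{Hmean}
\|\min(H,t)\|_2^2\ll\log 2t,\qquad t\geq1.
\end{equation}

Now suppose in addition that
\begin{equation}\label{meanzero}
\int_{F_\infty^\times}V(x,u/x)\,\frac{dx}{\NN x}=0,\qquad u\in F_\infty^\times.
\end{equation}
We claim that in this case
\begin{equation}\label{thetaZ}
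\DD\Theta(g)\ll\min(H(g),z^d).
\end{equation}
For $\xi=(\xi_1,\xi_2)\in(F_\infty^\times)^2$, a change of variables shows that $\int_{F_\infty}\Xi(t\xi)\,dt$ is a multiple of the Fourier transform of \eqref{meanzero} at $\xi_2/\xi_1$. So it vanishes, and by continuity it vanishes for every $\xi$ with $\xi_v\neq(0,0)$ at all places. The set of such $\xi$ is $G$-invariant. Differentiating along $G$, we obtain for the same $\xi$
\begin{equation}\label{lines}
\int_{F_\infty}\DD\Xi(t\xi)\,dt=0.
\end{equation}

By \eqref{thetaH} we may assume $z\sigma\leq1$. Let $\xi_0g$ be a shortest vector of $Lg$. Its component at every place has length $\asymp\sigma$, since otherwise a unit multiple would be shorter. We have $L\cap F\xi_0=\fb\xi_0$ for a fractional ideal $\fb\supset\OO$. Minimality and Minkowski's theorem give $\NN\fb\gg1$, so $\fb$ lies in a finite set. The function $t\mapsto\DD\Xi(t\xi_0g/\sigma)$ is uniformly smooth and decaying, and it has integral zero by \eqref{lines}. By Poisson summation, its sum over the lattice $z\sigma\fb$ is $O(1)$. The vectors in $F\xi_0$ therefore contribute $O(z^d)$ to $\DD\Theta(g)$.

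For any other $\xi\in L$, the determinant of $\xi$ and $\xi_0$ is a nonzero element of a fixed fractional ideal, whence $\|\xi g\|\gg1/\sigma\gg1$. In this range the right side of \eqref{count} is $O(y^{2d})$. So these vectors contribute $O(z^d)$ as well, and \eqref{thetaZ} is proved.

\section{Bounds for sums over primes}

\subsection{Weights and a combinatorial decomposition}\label{decomposition}

Let $W$ be smooth and supported in a fixed compact subset of $F_\infty^\times$. We write $\|W\|_*$ for its $C^j$-norm, where $j$ is large and fixed.

To prepare for Theorem~\ref{theorem3} we carry along a second weight $\Omega$. For general $F$ we take $\Omega=1$ and $\Delta=1$. For $F=\QQ$ we also allow the choice
\begin{equation}\label{Omega}
\Delta=X^{1/32},\qquad\Omega(x)=\Delta\int_I\omega_0(\Delta(x-y))\,dy.
\end{equation}
Here $I\subset[1,2]$ is an interval, and $\omega_0\geq0$ is a fixed smooth function of integral $1$ supported in $[-\frac12,\frac12]$. In this case $\int|\Omega^{(j)}|\ll\Delta^{j-1}$ for $j\geq1$. So the Fourier transform of $\Omega$ at $t$ and its Mellin transform at $it$ are both
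\begin{equation}\label{Omegabound}
\ll_j(1+|t|)^{-1}(1+|t|/\Delta)^{-j},\qquad j\geq0.
\end{equation}

Let $f\in\{\Lambda,\mu\}$. We claim that $\alpha\mapsto f(\alpha)W(\alpha/T)$ is a superposition, of total mass $\ll\|W\|_*(\log X)^{O(1)}$, of sequences of the following two types. All the fractional ideals come from a fixed finite set.

$\bullet$ Type I sequences are
\[\alpha\mapsto\sum_{\substack{crs=\alpha\\ c\in(\fr\fs)^{-1},\ r\in\fr,\ s\in\fs}}x_c\,V_1\left(\frac rR\right)V_2\left(\frac sS\right).\]
Here $V=V_1\otimes V_2$ is as in Section~\ref{thetasection}, the coefficients $x_c\ll\tau(c\fr\fs)^7$ are supported on $c\sim C:=T/(RS)$, and
\[1\leq R\leq S,\qquad S^d\geq X^{1/4},\qquad 1\ll C^d\ll X^{3/8}.\]

$\bullet$ Type II sequences are
\[\alpha\mapsto\sum_{\substack{mn=\alpha\\ m\in\fa^{-1},\ n\in\fa}}x_my_n.\]
Here $x_m\ll\tau(m\fa)^7$ is supported on $m\sim T/N$, while $y_n\ll\tau(n\fa^{-1})^7$ is supported on $n\sim N$, and
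\[X^{1/16}\ll N^d\ll X^{1/4}.\]

Let $\mu'$ be the restriction of $\mu$ to norms up to a large constant times $X^{1/4}$. On the ideals that concern us, Heath-Brown's identity reads
\[\mu=\sum_{i=1}^4(-1)^{i-1}\binom4i\,\mu'^{*i}*1^{*(i-1)},\qquad\Lambda=\mu*\log\NN.\]
So we must treat sums over factorizations $(\alpha)=\fn_1\cdots\fn_j$ with $j\leq8$, in which each factor carries one of the weights $\mu'$, $1$, $\log\NN$.

Fix the classes of the $\fn_i$, and choose $\fa_i$ with $\fa_1\cdots\fa_j=\OO$ such that each $\fn_i\fa_i$ is principal. The group $2^\ZZ\OO^\times$ is discrete and cocompact in $F_\infty^\times$, so there is $U\in C_c^\infty(F_\infty^\times)$ whose translates under this group add up to $1$. For $i<j$ we replace the sum over $\fn_i$ by a sum over powers of two $N_i$ and elements $n_i\in\fa_i$, with weight $U(n_i/N_i)$ and $\fn_i=n_i\fa_i^{-1}$. Define $n_j\in\fa_j$ and $N_j$ by $n_1\cdots n_j=\alpha$ and $N_1\cdots N_j=T$. Then $n_j\sim N_j$, so we can insert a redundant smooth cut-off in $n_j/N_j$. All the $N_i$ are $\gg1$, so there are $(\log X)^{O(1)}$ choices for them.

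Mellin inversion on $F_\infty^\times$ now separates the variables in $W(\alpha/T)$. The derivatives of the characters so introduced grow polynomially in their parameters, and this is absorbed by the decay of the Mellin transform of $W$. Each variable that came from $1$ or $\log\NN$ then carries a smooth weight. We call such a variable large if $N_i^d>X^{1/4}$. Every other variable has $N_i^d\ll X^{1/4}$. Let $M$ be the product of $N_i^d$ over the variables that are not large.

If $M\geq X^{1/16}$, then either one of these variables has $N_i^d\geq X^{1/16}$, or a subproduct of $M$ lies in $[X^{1/16},X^{1/8}]$. In both cases the sequence is of type~II. The same holds if at least four variables are large, for then each has $N_i^d\asymp X^{1/4}$. Otherwise there are one, two or three large variables. We take the largest as $s$ and the next as $r$. If there is only one, we take $\fr=\OO$, $R=1$, and a weight $V_1$ that isolates $r=1$. We get a sequence of type~I, because $C^d\leq M(X/M)^{1/3}\leq X^{3/8}$.

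\subsection{Admissible sequences}

Let $1\leq Z\leq X^{1/32}$. We call a sequence $(b(\nu))_{\nu\in\OO}$ \emph{$Z$-admissible} if it is supported on $\nu\sim T$, satisfies $\sum|b(\nu)|^2\ll X^{1+\eps}$, and has the form
\begin{equation}\label{admissible}
\sum_{\nu\in\OO}b(\nu)\psi(\nu x)=X^{1/2}\phi(\bn(x)\ba(T)),
\end{equation}
where $\phi$ is smooth on $\Gamma(q_0)\backslash G$ with $\|\DD\phi\|_\infty\ll Z$ and $\|\DD\phi\|_2\ll X^\eps$ for all $\DD$. We shall prove that such a sequence satisfies
\begin{equation}\label{mainbound}
\sum_{\alpha\in\OO}f(\alpha)\,(W\Omega)\left(\frac\alpha T\right)b(\alpha-h)\ll\|W\|_*\,Z^{1/2}X^{31/32+\eps},\qquad f\in\{\Lambda,\mu\}.
\end{equation}
By Section~\ref{decomposition}, it suffices to prove the bound $Z^{1/2}X^{31/32+\eps}$ with $f(\alpha)W(\alpha/T)$ replaced by a sequence of type~I or~II. We do so in the next two subsections.

\subsection{Sums of type I}

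We first absorb $\Omega$ into $b$. In the case \eqref{Omega}, write $\Omega(x)=\int\hat\Omega(t)\psi(tx)\,dt$ and replace $\phi$ by
\[g\mapsto\int_\RR\hat\Omega(t)\,\psi(th/T)\,\phi(g\bn(t))\,dt.\]
Since $\ba(T)\bn(t)=\bn(t/T)\ba(T)$, this multiplies $b(\nu)$ by $\Omega((\nu+h)/T)$. The adjoint action of $\bn(t)$ has norm $O(1+t^2)$. By \eqref{Omegabound} we then have, for either choice of $\Omega$,
\[\|\DD\phi\|_\infty\ll ZP^{\ord\DD}\log X,\qquad P:=\Delta^2,\qquad P^d\leq X^{1/16}.\]

Fix $c\sim C$ and put $\fl:=c\fr\fs$. Let $\Phi:=\phi\cdot\Theta^{[-c]}$, where the dilate is formed with $B=C$. This function is invariant under $\Gamma(\OO,\fl)$. By \eqref{dilate}, \eqref{theta} and \eqref{admissible},
\[\sum_{r,s}V\left(\frac rR,\frac sS\right)b(crs-h)=XC^{-d/2}\,\Phi_{-h}(\ba(T)).\]
The nonzero vectors of $L\bn(x)\ba(RS)$ have length $\gg(RS)^{-1/2}$, so $H^{[-c]}\ll X$ on the set $\cU$ belonging to $Y=T$. By \eqref{thetaH} and \eqref{Hmean}, condition \eqref{sobolev} holds with $K\ll ZX^\eps$. Hence \eqref{key} bounds the last display by
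\[ZX^\eps\bigl\{P^dX^{1/2}+P^{d/4}\NN(h,\fl)^{1/4}X^{3/4}C^{-d/2}\bigr\}.\]
We sum over $c$ with the help of \eqref{gcd}. As $C^d\ll X^{3/8}$, the total is
\[\ll ZX^\eps\bigl\{P^dC^dX^{1/2}+P^{d/4}C^{d/2}X^{3/4}\bigr\}\ll ZX^{61/64+\eps}\leq Z^{1/2}X^{31/32+\eps}.\]

\subsection{Sums of type II}

Here we remove $\Omega(mn/T)$ by Mellin inversion, which costs $O(\log X)$ by \eqref{Omegabound}. By Cauchy--Schwarz,
\begin{equation}\label{cauchy}
\Bigl|\sum_{m,n}x_my_nb(mn-h)\Bigr|^2\ll\frac{X^{1+\eps}}{N^d}\sum_{\substack{n_1,n_2\in\fa\\ n_1,n_2\sim N}}|D(n_1,n_2)|,
\end{equation}
where
\[D(n_1,n_2):=\sum_{m\in\fa^{-1}}b(mn_1-h)\overline{b(mn_2-h)}.\]
The terms with $n_1=n_2$ and $m\neq0$ contribute $O(X^{1+\eps})$ to the sum in \eqref{cauchy}, by the divisor bound. Those with $n_1=n_2$ and $m=0$ contribute $O(N^dX^{1/2+\eps})$, because \eqref{key} applied to $\phi$ gives $b(-h)\ll X^{1/4+\eps}$.

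Now let $n_1\neq n_2$, and put
\[\fn_i:=n_i\fa^{-1},\qquad\fg:=(\fn_1,\fn_2),\qquad B:=N/\NN\fg^{1/d}\gg1.\]
Choose $t\in F^\times$ with $t\sim\NN\fg^{-1/d}$ such that $\fe:=t\fa\fg$ is integral and of bounded norm. The integers $\ell_i:=tn_i$ satisfy $\ell_i\sim B$ and $(\ell_1,\ell_2)=\fe$. An element $m\in F$ lies in $\fa^{-1}$ if and only if both $mn_i$ lie in $\fg$. Therefore the pairs $(\nu_1,\nu_2)=(mn_1-h,mn_2-h)$ in $D(n_1,n_2)$ are exactly the solutions of
\[\nu_1\equiv\nu_2\equiv-h\ (\fg),\qquad\ell_2\nu_1-\ell_1\nu_2=k:=h(\ell_1-\ell_2)\neq0.\]

To impose the congruences we use
\[\tilde\phi(g):=\frac1{\NN\fg}\sum_j\psi(jh)\,\phi(\bn(j)g),\]
where $j$ runs over representatives of $(\fg\fd)^{-1}/\fd^{-1}$. The identity
\[\bn(j)\begin{pmatrix}a&b\\c&a'\end{pmatrix}\bn(-j)=\begin{pmatrix}a+jc&b+j(a'-a)-j^2c\\c&a'-jc\end{pmatrix}\]
shows that $\tilde\phi$ is invariant under $\Gamma(\fg,\fg^2)$, provided that $q\in q_0\fd^2$. Hence
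\[\Phi:=\tilde\phi^{[\ell_2]}\cdot\overline{\tilde\phi^{[\ell_1]}}\]
is invariant under $\Gamma(\fg,\fl)$, where $\fl:=\ell_1\ell_2\fg^2=\fe^2\fn_1\fn_2$. By \eqref{dilate} and \eqref{admissible},
\[D(n_1,n_2)=X\,\Phi_k(\ba(TB)).\]
Bounding one factor of $\Phi$ in $L^\infty$ and the other in $L^2$, we obtain \eqref{sobolev} with $P=1$ and $K\ll ZX^\eps$. Since $\NN\fl\asymp N^{2d}$ and $(TB)^d=XN^d/\NN\fg$, the bound \eqref{key} yields
\begin{equation}\label{Dbound}
D(n_1,n_2)\ll ZX^\eps\bigl\{\NN\fg\,X^{1/2}N^{d/2}+\NN\fg^{3/4}\NN(k,\fl)^{1/4}X^{3/4}N^{-d/4}\bigr\}.
\end{equation}

To control the common factors, put
\[G_1:=\NN\bigl((n_1-n_2)\fa^{-1},\fn_1^3\bigr),\qquad G_2:=\NN(h,\fn_1)\,\NN(h,\fn_2).\]
We have $\NN(h,\fl)\ll G_2$. As $(\ell_1-\ell_2,\ell_i)=\fe$, we also have
\[\NN\fg\cdot\NN(\ell_1-\ell_2,\fl)\ll\NN\bigl((\ell_1-\ell_2)\fg,\fg^3\bigr)\ll G_1.\]
So both $\NN\fg$ and $\NN\fg^{3/4}\NN(k,\fl)^{1/4}$ are $O(G_1+G_2)$. By \eqref{gcd}, the sum of $G_1+G_2$ over $n_1\neq n_2$ is $O(N^{2d}X^\eps)$. Inserting \eqref{Dbound}, we conclude that \eqref{cauchy} is
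\[\ll X^\eps\bigl\{X^2N^{-d}+ZX^{3/2}N^{3d/2}+ZX^{7/4}N^{3d/4}\bigr\}\ll ZX^{31/16+\eps}.\]
This completes the proof of \eqref{mainbound}.

\subsection{Moduli below the square root}

Let $\cE:=X(\log X)^{-A}$, with $A$ arbitrary and $\Omega=1$. Alternatively, if \eqref{zerofree} holds, let $\cE:=X^{47/48+\eps}$, with either choice of $\Omega$. We need the following form of the Bombieri--Vinogradov theorem:
\begin{equation}\label{BV}
\sum_{\substack{\NN\fu\ll X^{23/48}\\(\fu,h)=1}}\Biggl|\sum_{\alpha\equiv h\,(\fu)}\Lambda(\alpha)(W\Omega)\left(\frac\alpha T\right)-\frac{X}{\kappa\varphi(\fu)}\int_{F_\infty}W\Omega\Biggr|\ll\|W\|_*\,\cE.
\end{equation}
The proof follows the classical pattern. For a primitive character $\chi$ of $(\OO/\ff)^\times$, not necessarily trivial on units, put
\[\Psi(\chi):=\sum_\alpha\chi(\alpha)\Lambda(\alpha)(W\Omega)\left(\frac\alpha T\right)-\mathbf 1_{\ff=\OO}\,\frac X\kappa\int_{F_\infty}W\Omega.\]
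We detect the congruence by characters and pass to primitive ones, which costs $O(\|W\|_*\log X)$ for each $\fu$. The sum of $1/\varphi(\fu)$ over the multiples of $\ff$ in question is $O(\log X/\varphi(\ff))$. So it suffices to show that
\begin{equation}\label{primitive}
\sum_{\NN\ff\ll X^{23/48}}\frac1{\varphi(\ff)}\sideset{}{^*}\sum_{\chi\bmod\ff}|\Psi(\chi)|\ll\|W\|_*\,\cE.
\end{equation}
Let $Q_0$ be a large power of $\log X$ in the unconditional case, and let $Q_0=X^{1/48}$ under \eqref{zerofree}.

Suppose first that $\NN\ff\leq Q_0$. In the unconditional case we use Mitsui's theorem \cite{Mi}, in the form stated in \cite[Section~1.2]{Ka}. It concerns a convex open set $\mathcal C$ within distance $O(T)$ of the origin and a reduced class modulo $\ff$, where $\NN\ff\leq(\log X)^{O(1)}$. The sum of $\log\NN\varpi$ over the prime elements $\varpi\in\mathcal C$ in this class is
\[\frac{\vol(\mathcal C)}{\kappa\varphi(\ff)}+O\bigl(Xe^{-\delta\sqrt{\log X}}\bigr)\]
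for some $\delta>0$. Higher prime powers contribute $O(X^{1/2+\eps})$. Partial summation over boxes then gives an acceptable contribution to \eqref{primitive}.

Under \eqref{zerofree} we argue as follows. Expand $x\mapsto\sum_{u\in\OO^\times}\chi(u)W(ux/T)$ in the unitary characters $\eta$ of $F_\infty^\times$ for which $\chi\eta$ is trivial on units. The coefficients are values of the Mellin transform of $W$, so they decay rapidly. Each $\chi\eta$ is a character of principal ideals, and the average of its extensions to Hecke characters vanishes on the nonprincipal ones. The explicit formula \cite[Chapter~5]{IK} now gives $\Psi(\chi)\ll\|W\|_*X^{23/24+\eps}$. Here a pole occurs only for $\ff=\OO$, where it produces the term that we subtracted. For $F=\QQ$ the weight $\Omega$ is inserted by partial summation. The contribution to \eqref{primitive} is $\ll\|W\|_*Q_0X^{23/24+\eps}$, which is acceptable.

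Suppose next that $Q<\NN\ff\leq2Q$ with $Q_0\leq Q\ll X^{23/48}$, and apply the decomposition of Section~\ref{decomposition}. For $m\in\fa^{-1}$ and $n\in\fa$ we have $\chi(mn)=\chi(mt)\chi(n/t)$, where $t=t_\ff$ generates $\fa$ locally at the primes dividing $\ff$. The large sieve \cite{Hu} states that for $\delta$-separated points $\theta\in F_\infty/(\fa\fd)^{-1}$,
\[\sum_\theta\Bigl|\sum_{n\in\fa,\ \|n\|\ll N}y_n\psi(\theta n)\Bigr|^2\ll(N+\delta^{-1})^d\sum_n|y_n|^2.\]
The points of $F/(\fa\fd)^{-1}$ whose annihilator has norm at most $2Q$ are $\gg Q^{-2/d}$ apart. Expanding primitive characters by Gauss sums, we get
\[\sum_{\NN\ff\leq2Q}\frac{\NN\ff}{\varphi(\ff)}\sideset{}{^*}\sum_{\chi\bmod\ff}\Bigl|\sum_ny_n\chi(n/t)\Bigr|^2\ll(Q^2+N^d)\sum_n|y_n|^2.\]
We remove $\Omega$ by Mellin inversion and apply Cauchy--Schwarz. A sequence of type~II then contributes
\[\ll\bigl(QX^{1/2}+X^{31/32}+X/Q\bigr)(\log X)^{O(1)},\]
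which is acceptable. The same bound holds for a sequence of type~I with $S^d\leq X^{3/4}$, on taking $n=s$ and $m=cr$.

If $S^d>X^{3/4}$, we apply Poisson summation in $s$ instead. The zero frequency vanishes because $\chi$ is nontrivial. The other frequencies lie in $(\fs\ff\fd)^{-1}$, and $S\Delta^{-1}\NN\ff^{-1/d}\gg X^{1/(5d)}$. So the sum over $s$ is $O(1)$, and the contribution is $O(QX^{1/4+\eps})$. This proves \eqref{primitive}, and with it \eqref{BV}.

\section{Proof of Theorem~1}

We prove the theorem with $W_1\Omega$ in place of $W_1$. Choose a smooth function $\rho$ on $(0,\infty)$ that vanishes for $t\geq2$ and satisfies $\rho(t)+\rho(1/t)=1$. Pairing complementary divisors, we have
\[\tau(\nu)=2\sum_{\fu\mid\nu}\rho\bigl(\NN\fu/\sqrt{\NN\nu}\bigr).\]
Put $\omega(t):=\rho(t)-\rho(2t)$ and $w(t):=\omega(t)-\omega(2t)$. Both have compact support in $(0,\infty)$, and
\begin{equation}\label{wmean}
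\int_0^\infty w(t)\,\frac{dt}t=0.
\end{equation}
Let $J$ be the largest integer with $2^J\leq X^{1/48}$, and put $\rho_J:=\rho+J\omega$. Telescoping twice gives
\begin{equation}\label{telescope}
\rho(t)=\rho_J(2^Jt)+\sum_{0\leq i<J}(i+1)\,w(2^it).
\end{equation}

We claim that for $Z=2^i$ with $0\leq i<J$, the sequence
\[b(\nu):=W_2\left(\frac\nu T\right)\sum_{\fu\mid\nu}w\bigl(Z\NN\fu/\sqrt{\NN\nu}\bigr)\]
is $Z$-admissible. The support and mean square conditions are clear. Choose a smooth function $U_0$ on $F_\infty^\times$ that is invariant under positive scalars, has compact support modulo these scalars, and satisfies $\sum_{u\in\OO^\times}U_0(ux)=1$. Let $\fr$ run over representatives of the ideal classes, and write $\fu=r\fr^{-1}$ and $\nu=rs$, with $r\in\fr$ and $s\in\fs:=\fr^{-1}$. Then
\[b(\nu)=\sum_\fr\sum_{rs=\nu}V_\fr\left(\frac rR,\frac sS\right),\qquad R:=T^{1/2}Z^{-1/d},\quad S:=T^{1/2}Z^{1/d},\]
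where
\[V_\fr(x,y):=U_0(x)\,w\left(\frac{(\NN x/\NN y)^{1/2}}{\NN\fr}\right)W_2(xy).\]
Each $V_\fr$ is a fixed function in $C_c^\infty((F_\infty^\times)^2)$. It satisfies \eqref{meanzero}, as we see from \eqref{wmean} by integrating first over the positive scalars. Since $RS=T$, the identity \eqref{theta} gives \eqref{admissible}, with $\phi$ a finite sum of theta series for which $z^d=Z$. The required bounds for $\DD\phi$ follow from \eqref{thetaZ} and \eqref{Hmean}. This proves the claim.

By \eqref{mainbound}, the sum over $i$ in \eqref{telescope} therefore contributes
\[\ll2^{J/2}X^{31/32+\eps}\leq X^{47/48+\eps}\]
to $\cS(\Lambda,\tau)$. This step is unconditional.

The first term of \eqref{telescope} involves only moduli with $\NN\fu\ll X^{23/48}$. If $(\fu,h)\neq1$ and $\alpha\equiv h\ (\fu)$, then $\Lambda(\alpha)=0$ unless $(\alpha)$ is a power of a prime dividing $h$. Such terms contribute $O(X^\eps)$. For the remaining moduli we use the Mellin transform
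\[\tilde\rho_J(s)=\bigl(1+J(1-2^{-s})\bigr)\tilde\rho(s).\]
The function $\tilde\rho$ decays rapidly in vertical strips, and its only pole is at $0$. It is odd by the symmetry of $\rho$, so $\tilde\rho(s)=1/s+O(s)$. We apply Mellin inversion on the line $\Re s=1/\log X$, use \eqref{BV} with
\[W(x)=W_1(x)\,W_2(x-h/T)\,\NN(x-h/T)^{s/2},\]
and undo the inversion in the main term. Up to an error $O(\cE\log^2X)$, we find that $\cS(\Lambda,\tau)$ equals
\[\frac{2X}\kappa\int_{F_\infty}(W_1\Omega)\left(x+\frac hT\right)W_2(x)\sum_{(\fu,h)=1}\frac1{\varphi(\fu)}\,\rho_J\left(\frac{2^J\NN\fu}{\sqrt{X\NN x}}\right)dx.\]
A comparison of Euler factors shows that the inner sum is
\[\frac1{2\pi i}\int_{(1)}\zeta_F(1+s)E_h(s)\,2^{-Js}\tilde\rho_J(s)\,(X\NN x)^{s/2}\,ds.\]
We move the contour to $\Re s=-1/2$. There $E_h(s)\ll\tau(h)$, so the new integral is $O(X^{-1/5})$. The Laurent expansion of $2^{-Js}\tilde\rho_J(s)$ at $0$ begins with $1/s$ and has no constant term. Hence the residue at $s=0$ equals
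\[\kappa\Bigl\{E_h(0)\bigl(\tfrac12\log(X\NN x)+\gamma_F\bigr)+E_h'(0)\Bigr\}.\]
This gives \eqref{titchmarsh} with both of the stated error terms.

\section{Proof of Theorem~2}

Again we allow $W_1\Omega$ in place of $W_1$. Let $W_3\in C_c^\infty(F_\infty^\times)$ be a product of functions of the individual places, equal to $1$ on the support of $W_2$. We realize $\pi$ in its Whittaker model for the character of the adeles modulo $F$ whose infinite component is $\psi$.

At each infinite place $v$, every function in $C_c^\infty(F_v^\times)$ is the Kirillov function of a smooth vector; see \cite{BH1} and \cite[Section~3]{MV}. So we may take $y\mapsto\NN y^{1/2}W_3(y)$ as the Kirillov function at infinity. At a finite place $\fp$ we take the translate of the new vector whose Kirillov function is $\lambda_\pi(\fp^j)\NN\fp^{-j/2}$ on elements of valuation $j\geq0$, and zero elsewhere.

Let $\phi$ be the restriction to $G$ of the resulting smooth cusp form. It is invariant under some $\Gamma(q_0)$, and it is bounded together with all its derivatives. Up to a factor of modulus one coming from the central character, its Fourier expansion at $\bn(x)\ba(T)$ is \eqref{admissible} with
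\[b(\nu)=\lambda_\pi(\nu)\,W_3(\nu/T).\]
Parseval's identity gives $\sum|b(\nu)|^2\ll X$, so $b$ is $1$-admissible. The theorem follows from \eqref{mainbound} with $W(x)=W_1(x)W_2(x-h/T)$.

\section{Proof of Theorem~3}

Now $F=\QQ$ and $T=X$, and implied constants may depend on $h$. Choose $W_1=W_2$ equal to $1$ on $[\frac14,3]$, and let $\Omega$ be as in \eqref{Omega}. For large $X$ the weights $W_{1,2}$ are redundant in the sums of the last two sections, and only $\Omega(n/X)$ remains. This weight lies in $[0,1]$, and it agrees with the characteristic function of $XI$ outside two intervals of length $X^{31/32}$.

For the divisor function these two intervals contribute $O(X^{31/32+\eps})$, both to the sum and to the main term. The same bound holds for $\lambda_\pi$, by Cauchy--Schwarz and the classical Rankin--Selberg formula
\[\sum_{n\leq y}|\lambda_\pi(n)|^2=c_\pi y+O(y^{3/5+\eps}).\]
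Hence, uniformly for intervals $I\subset[1,2]$,
\[\sum_{n\in XI}f(n)\lambda_\pi(n-h)\ll X^{31/32+\eps}.\]
Every unitary Hecke character of $\QQ$ is a Dirichlet character times $n^{it}$, so the hypothesis of the theorem is the same as \eqref{zerofree}. Under that hypothesis we obtain
\[\sum_{n\in XI}\Lambda(n)\tau(n-h)=\int_{XI}\bigl\{E_h(0)(\log y+2\gamma_\QQ)+2E_h'(0)\bigr\}\,dy+O(X^{47/48+\eps}).\]
Both assertions follow on taking $I=(1,2]$ and summing over $X=x/2,\,x/4,\dots$.

\end{document}
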